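\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fB}{\mathfrak{B}}

\begin{document}

\title{Finiteness of singular times for three-dimensional Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the Ricci flow through singularities of any closed Riemannian three-manifold has only finitely many singular times in each bounded time interval. No symmetry or genericity is assumed. As a consequence, Perelman's ancient oval never occurs as a blowup limit, and all singularity models of three-dimensional Ricci flow are solitons.
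\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classification of ancient solutions lists the shapes that a flow could take near a point of large curvature. It does not say which of these shapes really occur, nor how many singularities the flow has. These two questions are linked by the ancient ovals.

\subsection{Ovals and the accumulation of singularities}
An ancient oval is a compact noncollapsed ancient solution that is not round. If an oval appears as a blowup limit, then the flow sheds smaller and smaller components, each of which disappears in a singularity of its own. For mean curvature flow this link was studied in \cite{CHH}. Choi, Daskalopoulos, Du, Haslhofer and Sesum \cite{CDDHS} name the accumulation of neckpinches and the finiteness of singular times among the motivations for their classification of bubble-sheet ovals in $\R^4$. Their classification has since been extended to all dimensions \cite{BL,CDZ}. Moreover, Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that \emph{generic} surfaces in $\R^3$, and generic mean-convex hypersurfaces, encounter only finitely many singularities.

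The paper \cite{CDDHS} also stresses the parallel with Ricci flow. In dimension three the list of possible models is complete \cite{Bre,BDS}, and it again contains an oval, which was constructed by Perelman \cite{P2}. Here, we settle both questions for three-dimensional Ricci flow, for \emph{every} initial metric.

\subsection{Ricci flow through singularities}
Perelman \cite{P1,P2} continued the Ricci flow of a closed three-manifold past its singularities by surgery, and predicted that a canonical flow is obtained as the surgery scale tends to zero. Kleiner and Lott \cite{KL1} constructed such a flow, called a \emph{singular Ricci flow}, and Bamler and Kleiner \cite{BK} proved that it is unique. It is a smooth four-dimensional spacetime $\cM$ whose time-slices $\cM_t$ may be incomplete or empty.

\begin{definition}[singular time]
A time $t$ is \emph{regular} if the scalar curvature is bounded on $\cM_{[t-\delta,t+\delta]}$ for some $\delta>0$. Otherwise, $t$ is a \emph{singular time}.
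\end{definition}

Near a regular time, $\cM$ is an ordinary Ricci flow on a closed manifold. For a flow with surgery the surgery times are discrete, since each surgery removes a definite amount of volume. This argument gives nothing when the surgery scale tends to zero, and it has remained open whether the singular times of the canonical flow can accumulate, see \cite{KL1,KL2,BK}.

\subsection{Main result and consequences}
Our main result shows that they cannot.

\begin{theorem}[finiteness of singular times]\label{thm_main}
Let $\cM$ be the singular Ricci flow starting at a closed Riemannian three-manifold. Then for every $T<\infty$ there are only finitely many singular times in $[0,T]$.
\end{theorem}

Thus, on a bounded time interval the canonical flow consists of finitely many smooth Ricci flows on closed manifolds. In particular, a flow that becomes extinct has finitely many singular times altogether. We make no claim about the limit $T\to\infty$ for flows that do not become extinct.

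By a blowup limit we mean a pointed limit of $\cM$, rescaled by the scalar curvature at a sequence of points with bounded times and with curvature tending to infinity.

\begin{corollary}[blowup limits]\label{cor_blowup}
Every blowup limit of a three-dimensional singular Ricci flow is, up to scaling, a quotient of the round shrinking sphere, a quotient of the round shrinking cylinder, or the Bryant soliton. Perelman's oval and its quotient do not occur.
\end{corollary}

\subsection{Related prior work}
Kleiner and Lott \cite{KL2} proved that the set of singular times has Minkowski dimension at most $1/2$. To our knowledge, it was not known to be countable. Rotationally symmetric neckpinches, nondegenerate and degenerate, were constructed in \cite{AK,AIK}. Their shape is governed by a monomial $y^N$ in the axial variable, as in the work of Herrero and Vel\'azquez \cite{HV} on the semilinear heat equation. For normal forms of mean curvature flow without symmetry see \cite{SX}. The classical finiteness theorems for problems in one space variable \cite{CM,AAG} rest on Sturm's theorem on the number of zeros.

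We borrow three ideas from elsewhere. Analyticity is obtained from Angenent's parameter trick \cite{Ang}. We use it on rhombi, which are the natural domains of analyticity for the heat equation with uncontrolled boundary values, c.f. \cite{DE}. Finally, trading a little of a complex domain for exponential accuracy is a device from averaging theory \cite{Nei}.

\subsection{Major new challenges}
Without symmetry there is no Sturm theorem. One would like to say instead that each cross-section of a neck has a predicted singular time, which is an analytic function of the axial variable, and hence has isolated critical points or is constant. There are two obstacles.

First, other singularities may accumulate at the given one from the past. We therefore do not know in advance that the flow is smooth, let alone uniformly analytic, on any neck of fixed length.

Second, a neck can be degenerate to infinite order without converging quickly to the round cylinder. The product of a circle with a non-round Ricci flow on $S^2$ is an example. Hence, unique continuation for the difference from the cylinder does not suffice. The flow has to be compared with another non-round neck, which must be constructed with an error smaller than any power of the scale.

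\subsection{Outline and intermediate results}
In Section \ref{sec_curves}, we represent singular points by \emph{type I curves}, i.e. curves along which the curvature blows up at the selfsimilar rate. They form a compact space, and their end times are exactly the singular times. A type I curve is either \emph{spherical} or \emph{cylindrical}. Both results above follow quickly from the next statement.

\begin{theorem}[local constancy]\label{thm_local}
Let $\gamma_j\to\gamma$ be type I curves. Then for large $j$ the curves $\gamma_j$ and $\gamma$ have the same end time, and they are both spherical or both cylindrical.
\end{theorem}

In Section \ref{sec_necks}, we continue necks holomorphically in the axial variable. We show that the predicted singular time is almost conserved on a complex rhombus, regardless of what happens outside the neck. This assigns an order $N\leq\infty$ to each cylindrical curve.

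In Section \ref{sec_finite}, we treat finite order. The predicted singular time is then close to a monomial at all small scales, while every other singularity nearby would force a critical point.

In Section \ref{sec_infinite}, we treat infinite order. We construct an exponentially accurate holomorphic approximation of the singular time. Using the three circles theorem, we deduce that a neck of fixed length survives until the end time, at which it collapses all at once.

In Section \ref{sec_conclusion}, we conclude the proofs.

\section{Type I curves}\label{sec_curves}

In this section, we describe singular points, which are missing from the spacetime, by curves that run into them. We fix $\cM$ and $T$, and allow all constants to depend on them. Passing to a double cover, we may assume that $\cM$ is orientable. We denote the scalar curvature by $R$, and use the following known facts.

\begin{enumerate}[(F1)]
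\item The function $R$ is bounded below and proper on $\cM_{[0,T+1]}$, see \cite{KL1}.
\item If $p_j\in\cM_{[0,T+1]}$ and $R(p_j)\to\infty$, then a subsequence of the flows based at $p_j$ and rescaled by $R(p_j)$ converges smoothly, on backward parabolic neighborhoods of arbitrary size, to a $\kappa$-solution, see \cite[Section 5]{KL1}. In particular, where $R$ is large we have $|\nabla^k\mathrm{Rm}|\leq C_kR^{1+k/2}$ and $|\partial_tR|\leq CR^2$.
\item Up to scaling and time shift, every three-dimensional $\kappa$-solution is the Bryant soliton, or a quotient of the round shrinking sphere, of the round shrinking cylinder, or of Perelman's oval \cite{Bre,BDS}.
\item Perelman's oval is compact and has positive sectional curvature. At time $-s$, as $s\to\infty$, its diameter is $O(\sqrt{s\log s})$, and the scalar curvature at its tips is $(1+o(1))s^{-1}\log s$, see \cite{ABDS}.
\end{enumerate}

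All curves satisfy $\gamma(t)\in\cM_t$. The speed $|\gamma'|$ is the length of the spatial vector $\dot\gamma-\partial_t$. The constants $A$ and $s_*$ in the following definition are fixed by Lemma \ref{lem_curves}.

\begin{definition}[type I curve]
A \emph{type I curve} with end time $t_\gamma\leq T$ is a locally Lipschitz curve $\gamma:(t_\gamma-s_*,t_\gamma)\to\cM$ such that, with $s=t_\gamma-t$,
\begin{equation}
A^{-1}\leq s\,R(\gamma(t))\leq A,\qquad |\gamma'(t)|\leq A s^{-1/2}.
\end{equation}
We write $\gamma_j\to\gamma$ if the end times converge and the curves converge locally uniformly.
\end{definition}

\begin{lemma}[existence and compactness]\label{lem_curves}
For suitable $A<\infty$ and $s_*>0$, every singular time in $[0,T]$ is the end time of a type I curve. Every sequence of type I curves has a convergent subsequence.
\end{lemma}

\begin{proof}
We claim that there are $A_1,R_0<\infty$ such that every $p\in\cM_{[0,T+1]}$ with $R(p)\geq R_0$ is the final point of a curve with the following properties. Its duration lies in $[1/R(p),A_1/R(p)]$, its speed is at most $A_1R(p)^{1/2}$, along it $A_1^{-1}\leq R/R(p)\leq A_1$, and at its initial point $R\leq R(p)/4$.

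Indeed, otherwise we apply (F2) to a sequence of counterexamples with $A_1,R_0\to\infty$. By (F3), the limit contains a point before time $-1$ with $R<1/5$. Joining it to the base point and transplanting the curve gives a contradiction.

Starting at $p$, we concatenate such curves backwards until $R<R_0$. The values of $1/R$ at the junctions grow geometrically, and they are comparable to the durations. Hence, on a time interval of definite length, $1/R$ is comparable to $1/R(p)+t(p)-t$, and the speed is at most $CR^{1/2}$. Now let $p$ run through a sequence with $R\to\infty$ whose times converge to the given singular time. By (F1) and the Arzel\`a-Ascoli theorem, the curves subconverge to a type I curve. The same argument gives compactness.
\end{proof}

\begin{lemma}[blowups along curves]\label{lem_blowup}
Let $\gamma_j$ be type I curves and let $s_j\to0$. Shift $t_{\gamma_j}$ to $0$ and rescale by $1/s_j$. Then a subsequence converges along the curves to a Ricci flow on $(-\infty,0)$ that becomes extinct at time $0$. It is a quotient of the shrinking sphere, of the shrinking cylinder, or of Perelman's oval.
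\end{lemma}

\begin{proof}
Apply (F2) at the points of $\gamma_j$ with rescaled times $-1/k$, and take a diagonal subsequence. By the bounds on curvature and speed, the curves converge and the limits for different $k$ extend each other. We obtain a flow on $(-\infty,0)$ whose restriction to each $(-\infty,-1/k]$ is a $\kappa$-solution. Its curvature blows up along the limit curve as $t\to0$. Hence, the assertion follows from (F3).
\end{proof}

We call $\gamma$ \emph{spherical} if it passes through a compact component $K$ of a time-slice $\cM_{t_1}$ with positive sectional curvature, and \emph{cylindrical} otherwise. By Lemma \ref{lem_blowup}, all blowups along a fixed cylindrical curve are quotients of the cylinder.

In the spherical case, $K$ shrinks to a round point at some time $t_2$ by \cite{Ham}. By (F1), its evolution is an open and closed subset of $\cM_{[t_1,t_2)}$. Every type I curve through $K$ stays in this set, and so has end time $t_2$. This applies to $\gamma$ and to all curves close to $\gamma$. Therefore,
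\begin{equation}\label{eq_spherical}
\text{Theorem \ref{thm_local} holds if $\gamma$ is spherical.}
\end{equation}

\section{Holomorphic necks}\label{sec_necks}

In this section, we continue necks to complex values of the axial variable and estimate their evolution. We will fix, in this order, a large constant $\Lambda\geq16$ and small constants $\lambda>0$ and $\eps>0$.

\subsection{The reduced dynamics}
Consider the shrinking cylinder $\bar g_s=dy^2+2s\,g_{S^2}$, where $s$ is the time remaining until extinction. We write nearby metrics on $\R\times S^2$ as
\begin{equation}
g=(1+\beta)\,dy^2+\sqrt{2s}\,(\sigma\otimes dy+dy\otimes\sigma)+2s\,(g_{S^2}+k),
\end{equation}
and set $h=(\beta,\sigma,k)$. For fixed $y$, we view $h$ as an element of the Banach space $\fB$ of complex-valued triples of class $C^{2,1/2}$ over $S^2$. All norms of $h$ are computed after rescaling to $s=1$.

We use the Ricci-DeTurck flow with background $\bar g_s$. This is a strongly parabolic system for $h$, whose linearization at $0$ is the Lichnerowicz heat equation, see \cite[Appendix A]{BK}. It is invariant under translations in $y$, and it depends holomorphically on $h$ and its first two derivatives. In particular, it makes sense for small complex $h$. A \emph{step} is the time interval during which the scale drops from $s$ to $s/\Lambda$. Solving the system for one step with data independent of $y$ defines a holomorphic map $F$ from a neighborhood of $0\in\fB$ to $\fB$, which does not depend on $s$.

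For data independent of $y$, the linearized equation is diagonalized by spherical harmonics. With $\nu=l(l+1)/2$, the modes of degree $l$ behave like
\begin{equation}
\beta\sim s^{\nu}\quad(l\geq0),\qquad \sigma\sim s^{\nu-1/2}\quad(l\geq1),\qquad k\sim s^{\nu-1},
\end{equation}
where $l\geq0$ for the trace of $k$ and $l\geq2$ for its trace-free part. The only modes that do not decay as $s\to0$ are constant $\beta$, and $k=fg_{S^2}$ with $f$ of degree at most one. Let $\fB_-$ be their spectral complement. Then $DF(0)$ has norm at most $C\Lambda^{-1/2}$ on $\fB_-$, with $C$ independent of $\Lambda$.

The five remaining modes are tangent to a family of exact solutions. For $\xi=(\xi_0,\xi')\in\C\times\C^3$ and $u\in\C$ close to zero, let $G(\xi,u)\in\fB$ correspond to
\begin{equation}
(1+\xi_0)\,dy^2+2s(1+u)\Big(\sqrt{1+\xi'\cdot\xi'}+\xi'\cdot\vartheta\Big)^{-2}g_{S^2},\qquad\vartheta\in S^2\subset\R^3.
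\end{equation}
For real parameters, the second factor is a round metric pulled back by a M\"obius map. Conformal maps of surfaces are harmonic, so the DeTurck vector field vanishes. Hence, we get a solution if $\xi$ and
\begin{equation}
U:=su
\end{equation}
are constant in time. By analytic continuation, the same holds for complex parameters. The solution becomes extinct at time $U$ after the background does, so we think of $U$ as the predicted singular time.

Writing $h=G(\xi,u)+w$ with $w\in\fB_-$ defines holomorphic coordinates $(\xi,u,w)$ near $0\in\fB$, which we use from now on. Fixing $\Lambda$ large, near $0$ we have
\begin{equation}\label{eq_F}
F(\xi,u,0)=(\xi,\Lambda u,0),\qquad\|D_wF^{w}\|\leq\Lambda^{-1/3},
\end{equation}
where $F^w$ is the $w$-component of $F$.

\subsection{Holomorphic continuation}
Let $s=1$. We measure solutions during one step in the parabolic $C^{2,1/2}$-norm. By Schauder theory and the contraction mapping principle, the system on $\R\times S^2$ with small complex initial value and small source term has a unique small solution. This solution depends holomorphically on the data and is bounded linearly by them.

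We also have a local estimate. If $f$ is the difference of two small solutions on $(-d,d)\times S^2$, where $d\geq2$, then its initial and final values satisfy
\begin{equation}\label{eq_localest}
|f_{\rm fin}(0)|\leq C\sup_{|y|<d-1}e^{-|y|}\,\|f_{\rm in}\|_{C^{2,1/2}((y-1,y+1)\times S^2)}+Ce^{-d}.
\end{equation}
Indeed, $f$ solves a linear system close to the Lichnerowicz heat equation, and we apply the Schauder estimate to $f/\cosh y$, cut off near $y=\pm d$.

Our complex domains are the rhombi
\begin{equation}
B(y_0,r)=\big\{y\in\C:\ |\mathrm{Re}(y-y_0)|+\lambda^{-1}|\mathrm{Im}(y-y_0)|<r\big\}.
\end{equation}
They are the balls of a norm, and we call them balls. Note that $B(y_0,r)$ lies between the discs of radius $\lambda r/2$ and $r$. A \emph{holomorphic solution} on a ball is a solution that is a bounded holomorphic function of $y$ with values in the parabolic H\"older space over $S^2$. By the Cauchy estimates, if it is small, then its restriction to any horizontal segment at distance at least one from the boundary is a small solution in the previous sense.

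\begin{lemma}[continuation]\label{lem_cont}
If $\lambda$ is small, then the following holds. Let $h$ be a solution on $(-r,r)\times S^2$ during one step, with $s=1$, $r>5$, and norm at most $\eta$.
\begin{enumerate}[(a)]
\item Suppose that $\eta$ is small, independently of $r$, and that $h_{\rm in}$ extends holomorphically to $B(0,r)$ with norm at most $\eta$. Then $h$ extends to a holomorphic solution on $B(0,r-5)$ with norm at most $C\eta$.
\item Suppose that $\eta$ is small depending on $r$. Then $h_{\rm fin}$ extends holomorphically to $B(0,r-5)$ with norm at most $C(r)\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply $h$ by a cutoff function that equals $1$ for $|y|\leq r-2$ and vanishes for $|y|\geq r-1$. The result $\tilde h$ solves the system on $\R\times S^2$ with a source of size $C\eta$, supported in $|y|\geq r-2$. Choose a smooth function $\chi\geq0$ with $|\chi'|\leq1$ and uniformly bounded higher derivatives, such that
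\begin{equation}
r-5-|y|\leq\chi(y)\leq(r-3-|y|)_+.
\end{equation}
For small real $\mu$, the function $\tilde h(y+\mu\chi(y))$ solves the system obtained by replacing $\partial_y$ with $(1+\mu\chi')^{-1}\partial_y$. The source is unchanged, since $\chi$ vanishes near its support.

Now let $\mu$ be complex, with $|\mathrm{Im}\,\mu|<\lambda$ and $|\mathrm{Re}\,\mu|<\lambda/r$. For $\lambda$ small, the linear part of the new system is a small perturbation of the original one. Where $\chi>0$, the point $y+\mu\chi(y)$ lies in $B(0,r-2)$. Hence, the initial value $\tilde h_{\rm in}(y+\mu\chi(y))$ is defined, is holomorphic in $\mu$, and has norm at most $C\eta$. We thus get solutions $h_\mu$ of norm at most $C\eta$ that depend holomorphically on $\mu$.

By uniqueness, $h_\mu(y)=\tilde h(y+\mu\chi(y))$ for real $\mu$. Therefore,
\begin{equation}
(1+\mu\chi')\,\partial_\mu h_\mu=\chi\,\partial_yh_\mu
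\end{equation}
holds for real $\mu$, and hence for all $\mu$. This is the Cauchy-Riemann equation for the function defined on $\{\chi>0\}$ by
\begin{equation}
H(y+iv\chi(y)):=h_{iv}(y),\qquad|v|<\lambda.
\end{equation}
The domain of $H$ contains $B(0,r-5)$, and $H$ solves the system by analytic continuation. This proves (a).

For (b), multiply $\chi$ by a function of time that increases from $0$ to $1$ during the step. The initial value then does not depend on $\mu$. The system acquires a first order term whose coefficient is bounded in terms of $r$, and the same argument applies.
\end{proof}

Next, we put $\cM$ into the DeTurck gauge. Our charts are immersions rather than embeddings, so that quotients of the cylinder need no separate treatment.

\begin{lemma}[local gauge]\label{lem_gauge}
For every $\eta>0$ there are $\eta',\bar s>0$ and $C<\infty$ with the following significance. Let $\Psi:(-r,r)\times S^2\to\cM_t$ be an immersion, where $t\leq T$, and suppose that $\Psi^*g$ is $\eta'$-close to $\bar g_s$ in $C^{2,1/2}$ for some $s\leq\bar s$. Then, on $|y|<r-C\sqrt s$, the map $\Psi$ is the initial value of a family of immersions $\Psi_{t'}$ into $\cM_{t'}$, defined during one step, such that $\Psi_{t'}^*g$ is a Ricci-DeTurck flow of norm at most $\eta$. The spatial speed of $\Psi_{t'}$ is at most $s^{-1/2}$.
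\end{lemma}

\begin{proof}
We first claim that the worldlines through the points with $|y|<r-C\sqrt s$ survive for one step, and that the metric pulled back along them stays as close to the shrinking cylinder as we like.

If not, consider counterexamples with $\eta',\bar s\to0$ and $C\to\infty$, centered at the offending points and rescaled to $s=1$. By (F1) and the derivative estimates in (F2), the worldlines survive for a definite time, with bounds on all covariant derivatives of the curvature. The flows subconverge to a complete Ricci flow of bounded curvature that starts at the cylinder. By uniqueness \cite{CZ}, it is the shrinking cylinder. Since the covariant derivatives of $\mathrm{Ric}$ then tend to zero, integrating $\partial_tg=-2\,\mathrm{Ric}$ shows that the convergence holds in $C^{2,1/2}$ in the given coordinates. Repeating this finitely many times covers the step, and gives a contradiction.

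Now cut off the difference from the shrinking cylinder near the two ends, which yields a family of metrics on $\R\times S^2$. Solve the harmonic map heat flow from this family to the shrinking cylinder, starting at the identity. The identity solves the unperturbed problem, so by Schauder theory the solution exists for the whole step and is close to the identity in the parabolic $C^{3,1/2}$-norm. Composing its inverse with the flow along worldlines gives $\Psi_{t'}$, away from the ends.
\end{proof}

\subsection{Runs}
We now allow a fixed parabolic rescaling of $\cM$. The scale $s$ is always assumed to be sufficiently small, both before and after this rescaling. We set
\begin{equation}
\Delta=s^{1/4},\qquad e(s)=\exp(-s^{-1/5}).
\end{equation}
A holomorphic map $h=(\xi,u,w):B\to\fB$ on a ball is \emph{admissible} at scale $s$ if
\begin{equation}
|\xi|\leq3\eps,\qquad|u|\leq3\eps,\qquad|w|\leq s^{1/8}.
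\end{equation}
It is \emph{geometric} if its restriction to the real axis is the pullback of the metric under an immersion into a time-slice of $\cM$. We call $h^+$ a \emph{successor} of $h$ on a ball if $h$ and $h^+$ are the initial and final values of a small holomorphic solution on that ball during one step. We write $\delta$ for the difference of corresponding quantities.

\begin{proposition}[one step]\label{prop_step}
If $\eps$ is small, then the following holds.
\begin{enumerate}[(a)]
\item If $h$ is admissible on $B(y_0,r)$ with $y_0\in\R$, then it has a successor on $B(y_0,r-\Delta)$. If $h$ is geometric, then a geometric successor is provided by Lemma \ref{lem_gauge}.
\item If $h$ is admissible and has the successor $h^+$ on $B(y,\Delta)$, then at the point $y$ we have
\begin{equation}
|w^+|\leq(s/\Lambda)^{1/8},\qquad|\xi^+-\xi|+|u^+-\Lambda u|\leq Cs^{1/8}.
\end{equation}
\item For two maps as in (b), at the point $y$ we have
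\begin{equation}
|\delta w^+|\leq\Lambda^{-1/3}|\delta w|+E,\qquad
|\delta\xi^+-\delta\xi|+|\delta u^+-\Lambda\,\delta u|\leq C|\delta w|+E,
\end{equation}
where $E=Cs^{1/8}\sup_{B(y,\Delta)}|\delta h|+Ce(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we solve along the real axis, either by Lemma \ref{lem_gauge} (local gauge) or by cutting off the initial value. We then apply Lemma \ref{lem_cont} (continuation). The loss of radius is $C\sqrt s\leq\Delta$.

For (b) and (c), rescale to $s=1$, so that $B(y,\Delta)$ has radius $d=s^{-1/4}$. For any small holomorphic $h$ on this ball, restrict $h$ to the horizontal line through $y$, and cut it off between the distances $d/4$ and $d/2$ from $y$. Let $S(h)$ be the final value at $y$ of the global solution with this initial value. By \eqref{eq_localest}, every successor satisfies
\begin{equation}\label{eq_S}
|h^+(y)-S(h)|\leq Ce^{-d/4}\leq e(s).
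\end{equation}
By the Cauchy estimates, the derivatives of $h$ in $y$ are $O(1/d)$ on the inner half of the ball. Comparing with the solution with constant initial value $h(y)$, and using \eqref{eq_localest} again, we get
\begin{equation}\label{eq_SF}
|S(h)-F(h(y))|\leq Cs^{1/4}.
\end{equation}
Together with \eqref{eq_F}, this proves (b). Here, we use that $\Lambda^{-1/3}s^{1/8}+Cs^{1/4}\leq(s/\Lambda)^{1/8}$ for small $s$.

The map $h\mapsto S(h)-F(h(y))$ is holomorphic, and satisfies \eqref{eq_SF}, on a fixed neighborhood of $0$ in the Banach space of bounded holomorphic maps on the ball. For small $\eps$, the admissible maps lie well inside this neighborhood. By the Cauchy estimate, the map therefore has Lipschitz constant at most $Cs^{1/4}$ on them. Moreover, if $|w|\leq s^{1/8}$, then $DF(\xi,u,w)=DF(\xi,u,0)+O(s^{1/8})$. Hence, (c) follows from \eqref{eq_F} and \eqref{eq_S}.
\end{proof}

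Set $s_k=\Lambda^{-k}s_0$ and $\Delta_k=s_k^{1/4}$, so that $\sum_{k\geq i}\Delta_k\leq2\Delta_i$. A \emph{run} is a sequence $h_i,h_{i+1},\dots$ at the scales $s_i,s_{i+1},\dots$, in which each term is a successor of the previous one. We write $U_k=s_ku_k$.

Suppose that $h_i$ is admissible and $|\xi_i|\leq2\eps$. By Proposition \ref{prop_step} (one step), we can continue the run as long as $|u_k|\leq3\eps$, losing $2\Delta_k$ in radius at step $k$. The conditions on $\xi$ and $w$ persist, and
\begin{equation}\label{eq_conserved}
|\xi_k-\xi_i|+s_i^{-1}|U_k-U_i|\leq Cs_i^{1/8}.
\end{equation}
Thus, the predicted singular time is almost conserved. For the difference of two runs, the error is even small relative to that difference.

\begin{lemma}[comparison of runs]\label{lem_compare}
Consider two runs from step $i$ to step $j$ on a ball $B(y_0,r)$, which are admissible before step $j$. Suppose that $\delta\xi_i=0$, $\delta w_i=0$ and $\delta U_i=c$. Then on $B(y_0,r-2\Delta_i)$ we have
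\begin{equation}
|\delta U_j-c|\leq Cs_i^{1/8}\Big(\sup_{B(y_0,r)}|c|+e(s_i)\Big),
\end{equation}
where $C$ does not depend on $j$.
\end{lemma}

\begin{proof}
Let $M=\sup|c|+e(s_i)$. We claim that, on the ball of radius $r-\sum_{i\leq l<k}\Delta_l$,
\begin{equation}
s_k|\delta w_k|\leq C_1s_k^{1/8}M,\qquad s_k|\delta\xi_k|+|\delta U_k-c|\leq C_2\big(s_i^{1/8}-s_k^{1/8}\big)M.
\end{equation}
This is trivial for $k=i$. If it holds for $k$, then $s_k|\delta h_k|\leq3M$ since $s_i$ is small. Hence, the error in Proposition \ref{prop_step}(c) satisfies $s_kE\leq Cs_k^{1/8}M$. Since $\Lambda^{-4/3}<\Lambda^{-1/8}$, the first inequality holds for $k+1$ if $C_1$ is large. The second one then holds for $k+1$ if $C_2$ is large.
\end{proof}

\subsection{Necks along type I curves}
If a curve passes through $\Psi(\{y\}\times S^2)$, we call $y$ its \emph{position} in the chart. Consider a geometric step at scale $s$, and a type I curve whose initial position has distance at least $\Delta$ from the ends of the successor's chart. In the chart, $R$ is comparable to $1/s$. As long as the curve stays there, it cannot end, and its speed is at most $Cs^{-1/2}$. Lifting it to the charts $\Psi_{t'}$, we conclude:
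\begin{equation}\label{eq_follow}
\text{the curve survives the step, and its position changes by at most $C\sqrt s$.}
\end{equation}

\begin{definition}[neck]
A \emph{neck} along $\gamma$ of \emph{scale} $s$ and \emph{radius} $\rho$ is an immersion $\Psi:(-\rho,\rho)\times S^2\to\cM_{t_\gamma-s}$ in which $\gamma$ has position $0$, such that $h$, taken with respect to $\bar g_s$, extends holomorphically to $B(0,\rho)$ and satisfies
\begin{equation}
|\xi|\leq\eps,\qquad|u|\leq\eps,\qquad|w|\leq(s/\rho^2)^{1/8}.
\end{equation}
Its \emph{length} is $L=\rho/\sqrt s$, and its \emph{profile} is the function $y\mapsto u(\rho y)$ on $B(0,1)$.

A sequence of necks, along possibly different curves, is \emph{stretching} if $s\to0$ and $L\to\infty$. A locally uniform limit of their profiles is a \emph{limit profile}.
\end{definition}

By Montel's theorem, limit profiles exist along subsequences. After rescaling to $\rho=1$, a long neck of small scale is admissible and geometric, so it can start a run. By the Cauchy estimates, at real points with $|y|\leq\frac34\rho$ we have
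\begin{equation}\label{eq_scalar}
sR=\frac1{1+u(y)}+O(L^{-1/4}).
\end{equation}

Along a cylindrical curve there are necks of arbitrarily large length and arbitrarily small scale, on which $|\xi|\leq\eps/2$. Indeed, for any given length, Lemma \ref{lem_blowup} (blowups along curves) provides real charts in which $h$ is as small as we like. After one step they become holomorphic, by Lemma \ref{lem_gauge} and Lemma \ref{lem_cont}(b). We then recenter them using \eqref{eq_follow}.

\begin{definition}[order]
The \emph{order} of a cylindrical curve $\gamma$ is the smallest order of vanishing at $0$ among all limit profiles of stretching sequences along $\gamma$. It is infinite if all of them vanish identically.
\end{definition}

\section{Singularities of finite order}\label{sec_finite}

In this section, we prove Theorem \ref{thm_local} (local constancy) for curves of finite order.

\subsection{Zooming in}
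The \emph{relative position} of a curve in a neck is its position divided by the radius.

\begin{lemma}[zooming and recentering]\label{lem_zoom}
Consider a stretching sequence of necks along $\gamma_j$, with scales $s_j$, radii $\rho_j$ and limit profile $p$.
\begin{enumerate}[(a)]
\item We have $p(0)=0$.
\item Let $\theta>0$ be smaller than a fixed constant, and let $i\geq0$ be an integer with $\Lambda^i\sup_{B(0,\theta)}|p|<\eps$. Then for large $j$ we can run $i$ steps and restrict to the ball of radius $\theta\rho_j$ about the position of $\gamma_j$. After a normalization, this is a neck along $\gamma_j$ of scale $\Lambda^{-i}s_j$ and of radius between $\theta\rho_j/2$ and $2\theta\rho_j$. The new limit profile is $\Lambda^ip(\theta y)$.
\item Suppose that type I curves $\gamma_j'$ pass through the necks at relative positions converging to some $y_*\in[-\frac23,\frac23]$. Then for small $\theta>0$ there is a stretching sequence along $\gamma_j'$ with limit profile
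\begin{equation}
y\mapsto\frac{1+p(y_*+\theta y)}{1+p(y_*)}-1.
\end{equation}
\end{enumerate}
\end{lemma}

We call the operation in (b) \emph{zooming by $\theta$}.

\begin{proof}
In the situation of (c), let $s_j'$ be the time that remains until $t_{\gamma_j'}$. It is comparable to $s_j$. Apply Lemma \ref{lem_blowup} with the curves $\gamma_j'$ and the scales $s_j'$. The time $-1$ slice of the limit is covered by a round cylinder. Hence, the limit is a quotient of the shrinking cylinder, and $s_j'R\to1$ at the base points. By \eqref{eq_scalar}, this means that
\begin{equation}\label{eq_endtime}
s_j'/s_j\to1+p(y_*).
\end{equation}
Taking $\gamma_j'=\gamma_j$ gives (a).

For (b), rescale to $\rho_j=1$. By \eqref{eq_conserved}, we can run $i$ steps on a ball slightly larger than $B(0,\theta)$, and the resulting $u$ converges to $\Lambda^ip$. By \eqref{eq_follow}, the position of $\gamma_j$ tends to $0$.

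To normalize, we pull back by a translation and a dilation of $y$ and by a M\"obius map of $S^2$, chosen so that the value of $\xi$ at the position of $\gamma_j$ is removed. This acts boundedly on tensors, preserves the family $G$, and does not change $u$ on it. By the Cauchy estimates, the new $\xi$ is at most $C\theta\eps+o(1)$ on the small ball. The function $u$ changes by $o(1)$, and $|w|$ is multiplied at most by a fixed constant. On the other hand, shrinking the radius relaxes the required bound for $w$ by a factor comparable to $\theta^{-1/4}$. Hence, for small $\theta$ we obtain a neck.

For (c), restrict to the ball of radius $\theta\rho_j$ about the position of $\gamma_j'$, and replace the background $\bar g_{s_j}$ by $\bar g_{s_j'}$. On the family $G$, this replaces $1+u$ by $(1+u)s_j/s_j'$. In view of \eqref{eq_endtime}, we obtain necks with the asserted limit profile by normalizing as before.
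\end{proof}

Given $N\geq1$ and a small $\delta>0$, we call a neck an \emph{$N$-neck} if its profile differs on $B(0,1)$ by at most $\delta|b|$ from a monomial $by^N$, where $\eps/(4\Lambda)\leq|b|\leq\eps$. By \eqref{eq_scalar}, if $\delta\leq2^{-N-2}$ and the length is large, then
\begin{equation}\label{eq_nonconstant}
\text{the values of $sR$ at $y=0$ and $y=\rho/2$ differ by at least $c_N>0$.}
\end{equation}

\begin{lemma}[persistence]\label{lem_persist}
Let $\mathcal F$ be a family of type I curves such that every limit profile along curves in $\mathcal F$ vanishes at least to order $N\geq1$ at $0$. If $\theta$ and $\delta$ are small depending on $N$, then there is an $L_0<\infty$ with the following significance. Every $N$-neck along a curve in $\mathcal F$, of length at least $L_0$ and scale at most $1/L_0$, can be zoomed by $\theta$ to an $N$-neck. In doing so, the scale is multiplied by a factor in $[\theta^N/C,C\theta^N]$, where $C$ is independent of $\theta$.

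Moreover, if some limit profile has order exactly $N$, then there is a stretching sequence of $N$-necks along the same curves.
\end{lemma}

\begin{proof}
If there is no such $L_0$, then there is a stretching sequence of counterexamples. Its limit profile $p$ differs by at most $\delta|b|$ from some $by^N$, and vanishes at least to order $N$. By the Cauchy estimates, near $0$ we have
\begin{equation}
|p(y)-b'y^N|\leq C_N\delta|b|\,|y|^{N+1},\qquad|b'-b|\leq C_N\delta|b|.
\end{equation}
Choose $i\geq0$ such that $b''=\Lambda^i\theta^Nb'$ satisfies $\eps/(2\Lambda)<|b''|\leq\eps/2$. If $\theta$ and $\delta$ are small, then $\Lambda^ip(\theta y)$ differs from $b''y^N$ by at most $\delta|b''|/2$ on $B(0,1)$. Hence, Lemma \ref{lem_zoom}(b) produces $N$-necks, which is a contradiction. The last assertion follows in the same way, zooming once by a sufficiently small factor.
\end{proof}

\subsection{Singularities are critical points}
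The next statement applies to all type I curves, including spherical ones.

\begin{proposition}[critical point]\label{prop_critical}
Every limit profile $p$ satisfies $p'(0)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_zoom}(a), we can apply Lemma \ref{lem_persist} (persistence) with $N=1$ to the family of all type I curves. If $p'(0)\neq0$, we get a stretching sequence of $1$-necks. Each zoom multiplies the radius by a factor in $[\theta/2,2\theta]$, and the scale by a factor in $[\theta/C,C\theta]$. For small $\theta$ it therefore at least halves the length.

We zoom each neck until its length first drops below $L_0$. The last length lies in $[\theta L_0/2,L_0]$, and the number of zooms tends to infinity along the sequence. We take $L_0$ so large that \eqref{eq_nonconstant} applies to the last neck.

Now blow up along the curves at the scale of the last neck. By \eqref{eq_nonconstant}, the time $-1$ slice of the limit has nonconstant scalar curvature. By Lemma \ref{lem_blowup}, the limit is thus Perelman's oval or its quotient.

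Consider the neck that occurred $m$ zooms before the last one. After the blowup, its scale $\sigma_m$ lies between $(C\theta)^{-m}$ and $(C/\theta)^m$, and its radius is at least $(2\theta)^{-m}$. For small $\theta$, the radius is therefore at least $\sigma_m^{3/4}$. Lifting paths, we see that the image of the neck contains the metric ball of half this radius about the curve. Hence, there are times $-\sigma_m\to-\infty$ at which the oval contains a ball of radius $\frac12\sigma_m^{3/4}$ with $R\leq2/\sigma_m$. By (F4), for large $m$ this ball is the entire oval, while the curvature at the tips is much larger. This is a contradiction.
\end{proof}

\begin{proposition}[finite order]\label{prop_finite}
Theorem \ref{thm_local} holds if $\gamma$ is cylindrical of finite order.
\end{proposition}

\begin{proof}
Let $N$ be the order. We apply Lemma \ref{lem_persist} with $\mathcal F=\{\gamma\}$, choosing first $\theta$ and then $\delta\ll\theta^N$. Start with a long $N$-neck of very small scale, and zoom repeatedly.

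All blowups along $\gamma$ are quotients of the cylinder. Hence, by \eqref{eq_nonconstant}, for any $L_1\geq L_0$ there is no $N$-neck along $\gamma$ of sufficiently small scale whose length lies in $[\theta L_0/2,L_1]$. Since a zoom multiplies the length by at least $\theta/2$, the length never drops below $L_0$. We thus get an infinite sequence of $N$-necks $\mathfrak n_k$, and their lengths tend to infinity.

For fixed $k$ and large $j$, the curve $\gamma_j$ passes through $\mathfrak n_k$ at a relative position $y_{j,k}$, which tends to $0$ as $j\to\infty$. Fix a large $k_0$. If $k\geq k_0$ and $|y_{j,k}|\leq\theta/2$, then by \eqref{eq_follow} the curve $\gamma_j$ also passes through $\mathfrak n_{k+1}$, at a relative position with $|y_{j,k+1}|\leq2/3$. Starting at $k_0$, we define $y_{j,k}$ in this way for as long as possible.

Suppose that for infinitely many $j$ there is a first index $k_j$ with $|y_{j,k_j}|>\theta/2$. Then $k_j\to\infty$, so the necks $\mathfrak n_{k_j}$ are stretching. Along a subsequence, they have a limit profile $p$, and $y_{j,k_j}\to y_*$ with $\theta/2\leq|y_*|\leq2/3$. Since $\delta\ll\theta^N$, the Cauchy estimates give $p'(y_*)\neq0$. By Lemma \ref{lem_zoom}(c), there is a limit profile along $\gamma_j$ with nonzero derivative at $0$. This contradicts Proposition \ref{prop_critical} (critical point).

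Hence, for large $j$, the curve $\gamma_j$ passes through all $\mathfrak n_k$ with $k\geq k_0$. Its curvature thus blows up exactly at time $t_\gamma$. It is not spherical, since these necks are arbitrarily long, whereas a component that shrinks to a round point contains no such necks shortly before its extinction.
\end{proof}

\section{Singularities of infinite order}\label{sec_infinite}

In this section, $\gamma$ is a cylindrical curve of infinite order. We show that a neck of fixed radius survives until the end time.

\subsection{The maximal run}
Take a neck along $\gamma$ with $|\xi|\leq\eps/2$, of sufficiently large length and sufficiently small scale. Rescale it to radius $\rho_0=1$, and set $y_0=0$. We define a geometric run inductively as follows.

Given $h_k$ on $B(y_k,\rho_k)$, let $h_{k+1}$ be a geometric successor on $B(y_k,\rho_k-\Delta_k)$, and let $y_{k+1}$ be the position of $\gamma$. Let $\rho_{k+1}$ be the largest number such that
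\begin{equation}
\rho_{k+1}\leq\rho_k-3\Delta_k\qquad\text{and}\qquad|u_{k+1}|\leq\eps\ \text{ on }B(y_{k+1},\rho_{k+1}).
\end{equation}
By \eqref{eq_follow}, the balls are nested, and $|y_k-y_i|\leq C\sqrt{s_i}$ for $k\geq i$. By Proposition \ref{prop_step} and \eqref{eq_conserved}, each $h_k$ defines a neck along $\gamma$ of radius $\rho_k$, as long as $\rho_k>0$. Our goal is the following.

\begin{proposition}[tube]\label{prop_tube}
We have $\inf_k\rho_k>0$.
\end{proposition}

We first show that the radii cannot decay like a power of the scale.

\begin{lemma}[slow shrinking]\label{lem_slow}
The run continues forever, and for every $\alpha>0$ we have $\rho_k\geq s_k^\alpha$ for all large $k$.
\end{lemma}

\begin{proof}
Fix an integer $m$. Since the order is infinite, $|u_k|\leq\frac12\eps\Lambda^{-m}$ on $B(y_k,\rho_k/2)$, provided that the $k$-th neck is long enough and its unrescaled scale is small enough. By \eqref{eq_conserved}, the bound $|u|\leq\eps$ then persists on this ball for $m$ more steps, up to the losses in radius. If in addition $\Delta_k\leq\rho_k/100$, we infer that
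\begin{equation}\label{eq_quarter}
\rho_{k+m}\geq\rho_k/4.
\end{equation}
First choose $m$ with $\Lambda^m\geq4^{100}$. If the initial neck was chosen suitably for this $m$, then \eqref{eq_quarter} applies inductively at all multiples of $m$. This gives $\rho_k\geq\frac14s_k^{1/100}$ for all $k$. In particular, the lengths tend to infinity and $\Delta_k/\rho_k\to0$. Hence, for any $m$, the inequality \eqref{eq_quarter} holds for all large $k$. This implies the assertion.
\end{proof}

\subsection{An exponentially accurate singular time}
The error in \eqref{eq_conserved} is a fixed power of the scale, which is not enough to rule out $\rho_k\to0$. We now construct a holomorphic function that predicts the radii for a very large number of steps.

\begin{proposition}[effective singular time]\label{prop_effective}
For large $i$, set $K=\lfloor s_i^{-1/32}\rfloor$ and $D=s_i^{1/8}$. There is a holomorphic function $c$ on $B(y_i,\rho_i-D)$, with $|c|\leq1$, such that $M(r):=\sup_{B(y_i,r)}|c|$ has the following properties for $i\leq j\leq i+K$.
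\begin{enumerate}[(a)]
\item $M(\rho_j-D)\leq s_j$.
\item If $r\leq\rho_i-D$ and $M(r)\leq\eps s_j/4$, then $\rho_j\geq r-D$.
\end{enumerate}
\end{proposition}

\begin{proof}
All balls in this proof are centered at $y_i$. We use that, as $i\to\infty$,
\begin{equation}\label{eq_sizes}
K^2\Delta_i=o(D),\qquad e(s_i)=o(s_{i+K}).
\end{equation}

\emph{Step 1: a reference run.} We claim that for each $0\leq k\leq K$ there is an admissible run from step $i$ to step $i+k$, on a ball of radius at least $\rho_i-CkK\Delta_i$, with the following two properties. Its initial value differs from $h_i$ only in the component $u$, and $|u|\leq\eps/(4\Lambda)$ at all of its steps. This run need not be geometric.

For $k=0$ we replace $u_i$ by $0$. Suppose that we have such a run for some $k<K$. Continue it by one step. By Proposition \ref{prop_step}(b), the resulting function $d:=U_{i+k+1}$ satisfies $|d|\leq\eps s_{i+k+1}/3$. Subtract $d$ from the initial value of $U$, and start a new run.

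After each step of the new run we apply Lemma \ref{lem_compare} (comparison of runs), which costs $C\Delta_i$ in radius. Together with \eqref{eq_sizes}, it gives
\begin{equation}
\big|U_j^{\rm new}-U_j^{\rm old}+d\big|\leq Cs_i^{1/8}s_{i+k+1}.
\end{equation}
In particular, $|u_j^{\rm new}|\leq\eps$, so the new run can be continued up to $j=i+k+1$. At this last step, $U^{\rm old}$ and $d$ cancel, and so $|u_{i+k+1}^{\rm new}|\leq Cs_i^{1/8}$. By Proposition \ref{prop_step}(b), we have
\begin{equation}
|u_j^{\rm new}|\leq\Lambda^{-1}|u_{j+1}^{\rm new}|+Cs_j^{1/8}.
\end{equation}
Going backwards, we get $|u_j^{\rm new}|\leq Cs_i^{1/8}\leq\eps/(4\Lambda)$ at all steps. This proves the claim.

Taking $k=K$, we obtain a reference run on the ball of radius $\rho_i-D/10$, with $|U_j^{\rm ref}|\leq\eps s_j/4$ for $i\leq j\leq i+K$. We define
\begin{equation}
c:=U_i-U_i^{\rm ref},
\end{equation}
and note that $|c|\leq2\eps s_i$.

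\emph{Step 2: proof of (a).} For $r+2\Delta_i\leq\rho_j-D/2$, both the maximal run and the reference run are admissible up to step $j$ on the ball of radius $r+2\Delta_i$. Since $|U_j-U_j^{\rm ref}|\leq2\eps s_j$ there, Lemma \ref{lem_compare} yields
\begin{equation}
M(r)\leq2\eps s_j+Cs_i^{1/8}\big(M(r+2\Delta_i)+e(s_i)\big).
\end{equation}
Iterating this $K$ times, starting at $r=\rho_j-D$, gives
\begin{equation}
M(\rho_j-D)\leq3\eps s_j+(Cs_i^{1/8})^K\,2\eps s_i\leq s_j.
\end{equation}

\emph{Step 3: proof of (b).} We show by induction that $\rho_k\geq r-10(k-i+1)\Delta_i$ for $i\leq k\leq j$. This is clear for $k=i$. Suppose that it holds for some $k<j$. Then Lemma \ref{lem_compare} applies up to step $k+1$. On the ball of radius $r-10(k-i+1)\Delta_i-5\Delta_i$ it gives
\begin{equation}
|U_{k+1}|\leq|U_{k+1}^{\rm ref}|+M(r)+Cs_i^{1/8}\big(M(r)+e(s_i)\big)\leq\eps s_{k+1}.
\end{equation}
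By the maximality of $\rho_{k+1}$, the induction proceeds. Since $10(K+1)\Delta_i\leq D$, this proves (b).
\end{proof}

\subsection{Proof of the tube proposition}
Suppose towards a contradiction that $\rho_k\to0$. For $x\geq0$ set
\begin{equation}
\ell(x):=\max\{\log(1/s_k):\ \rho_k\geq e^{-x}\}.
\end{equation}
This function is finite and nondecreasing. By Lemma \ref{lem_slow} (slow shrinking),
\begin{equation}\label{eq_superlinear}
\ell(x)/x\to\infty\qquad\text{as }x\to\infty.
\end{equation}
The three circles theorem will show that $\ell$ is almost concave unless it is huge. Since a concave function cannot satisfy \eqref{eq_superlinear}, this leads to the following.

\begin{lemma}[fast growth]\label{lem_fast}
There is an $A_0<\infty$ such that $\ell(x+A_0)>\exp(\ell(x)/64)$ for all large $x$.
\end{lemma}

\begin{proof}
Given a large number $a$, let $i$ be the last step with $\rho_i\geq e^{-a}$, so that $\ell(a)=\log(1/s_i)$. Let $c$, $K$ and $D$ be as in Proposition \ref{prop_effective} (effective singular time). By \eqref{eq_superlinear}, we have $D\ll e^{-100a}$. Set
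\begin{equation}
\kappa(a):=\log(1/s_{i+K})\geq\tfrac12\exp(\ell(a)/32).
\end{equation}
For $x\geq a+C$, the disc of radius $e^{-x}$ about $y_i$ lies in the domain of $c$, and we define
\begin{equation}
\psi(x):=\min\Big\{\kappa(a),\ -\log\max_{|y-y_i|\leq e^{-x}}|c(y)|\Big\}.
\end{equation}
This function is nonnegative and nondecreasing. By Hadamard's three circles theorem, it is concave. Since balls and discs are comparable, parts (b) and (a) of Proposition \ref{prop_effective} give, respectively, the two inequalities
\begin{equation}\label{eq_sandwich}
\psi(x-1)-C\leq\min\{\ell(x),\kappa(a)\}\leq\psi(x+C)\qquad\text{for }a+C+1\leq x\leq100a.
\end{equation}

Fix a constant $A_1$ much larger than $C$. For a large number $b$, set
\begin{equation}
x_j=b+2^jA_1,\qquad\ell_j=\ell(x_j).
\end{equation}
Note that $\ell_j\geq x_j\geq2^j$ by \eqref{eq_superlinear}. We apply the above with $a=x_j$. Since $\psi$ is concave and nonnegative, \eqref{eq_sandwich} shows that its slope to the right of $x_{j+1}-1$ is at most $C2^{-j}\ell_{j+1}$. Hence, at the points $x_{j+1},x_{j+2},x_{j+3}$, the functions $\psi$ and $\min\{\ell,\kappa(x_j)\}$ differ by at most $C2^{-j}\ell_{j+1}$. By concavity,
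\begin{equation}
\psi(x_{j+3})\leq3\psi(x_{j+2})-2\psi(x_{j+1}).
\end{equation}
We infer that
\begin{equation}\label{eq_recursion}
\ell_{j+3}\leq3\ell_{j+2}-2\ell_{j+1}+C2^{-j}\ell_{j+1},
\end{equation}
provided that the right hand side is less than $\kappa(x_j)$.

Now consider
\begin{equation}
Q_j:=2^{-j}\max\{\ell_{j+1},\ \ell_{j+2}-\ell_{j+1}\}.
\end{equation}
The right hand side of \eqref{eq_recursion} is at most $C2^jQ_j$. Whenever \eqref{eq_recursion} holds, we get
\begin{equation}
Q_{j+1}\leq(1+C2^{-j})Q_j.
\end{equation}
Suppose that $\ell_2\leq\exp(\ell_0/64)$. We claim that then \eqref{eq_recursion} holds for all $j$. Indeed, if it holds for all indices less than $j$, then $Q_j\leq CQ_0\leq C\exp(\ell_0/64)$. Therefore, for large $b$,
\begin{equation}
C2^jQ_j\leq C\ell_j\exp(\ell_j/64)<\kappa(x_j),
\end{equation}
and so it holds for $j$ as well. Hence, the sequence $Q_j$ is bounded, which contradicts \eqref{eq_superlinear}. We conclude that $\ell_2>\exp(\ell_0/64)$ for all large $b$. This proves the lemma with $A_0=3A_1$.
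\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_tube}]
Let $i$ be large, and apply Lemma \ref{lem_fast} (fast growth) with $x=\log(1/\rho_i)$. Since $\ell(x)\geq\log(1/s_i)$, we find a step $j$ with
\begin{equation}
\rho_j\geq e^{-A_0}\rho_i,\qquad\log(1/s_j)\geq s_i^{-1/64}.
\end{equation}
Replacing $j$ by $\min\{j,i+K\}$ preserves both inequalities. Hence, by Proposition \ref{prop_effective}(a),
\begin{equation}
-\log|c|\geq s_i^{-1/64}\qquad\text{on }B\big(y_i,\tfrac12e^{-A_0}\rho_i\big).
\end{equation}

The function $-\log|c|$ is nonnegative and superharmonic on $B(y_i,\rho_i-D)$, unless $c$ vanishes identically. It therefore dominates $s_i^{-1/64}$ times the harmonic measure of the smaller ball. On a ray from $y_i$, a point at relative distance $\eta$ from the boundary is reached by a Harnack chain of $C\log(1/\eta)$ discs. Thus, there are fixed constants $c_1>0$ and $q<\infty$ such that for $0<\eta<1/2$ we have
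\begin{equation}
M\big((1-\eta)(\rho_i-D)\big)\leq\exp\big(-c_1\eta^qs_i^{-1/64}\big).
\end{equation}
Take $\eta=i^{-2}$. Since $s_i=\Lambda^{-i}s_0$, the right hand side is less than $\eps s_{i+1}/4$ for large $i$. By Proposition \ref{prop_effective}(b) and Lemma \ref{lem_slow}, we conclude that
\begin{equation}
\rho_{i+1}\geq(1-i^{-2})\rho_i-2s_i^{1/8}\geq(1-2i^{-2})\rho_i
\end{equation}
for all large $i$. Since $\sum i^{-2}<\infty$, this contradicts $\rho_i\to0$, and thus proves the proposition.
\end{proof}

\section{From local constancy to finiteness}\label{sec_conclusion}

In this section, we conclude the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm_local}]
By \eqref{eq_spherical} and Proposition \ref{prop_finite} (finite order), we may assume that $\gamma$ is cylindrical of infinite order. By Proposition \ref{prop_tube} (tube), the maximal run satisfies $\rho_k\geq\rho_\infty>0$ for all $k$. Fix $i$ with $\Delta_i\ll\rho_\infty$.

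For large $j$, the curve $\gamma_j$ passes through the $i$-th chart at a position within $\rho_\infty/4$ of $y_i$. By \eqref{eq_follow}, it then passes through the $k$-th chart for every $k\geq i$, at a position within $\rho_\infty/2$ of $y_k$. Hence, its curvature blows up exactly at time $t_\gamma$. Since the lengths of these necks tend to infinity, it is not spherical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose that there are infinitely many distinct singular times $t_j\in[0,T]$. By Lemma \ref{lem_curves} (existence and compactness), they are the end times of type I curves $\gamma_j$, and a subsequence of these curves converges. By Theorem \ref{thm_local} (local constancy), the $t_j$ are eventually constant along this subsequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_blowup}]
By (F2) and (F3), we only have to rule out Perelman's oval and its quotient. Suppose that one of them is the blowup limit at points $p_j$ with times at most $T-1$. For large $j$, the point $p_j$ then lies in a compact component $K_j$ of its time-slice with positive sectional curvature. This component becomes extinct within time $C/R(p_j)\to0$.

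Apply the construction in the proof of Lemma \ref{lem_curves} to points in the evolution of $K_j$ whose times approach the extinction time. This gives a type I curve $\gamma_j$ that ends in this extinction and passes through $K_j$. In particular, $\gamma_j$ is spherical.

After passing to a subsequence, we have $\gamma_j\to\gamma$. By Theorem \ref{thm_local}, the curve $\gamma$ is spherical as well, so it passes through a compact component $K$ with positive sectional curvature. For large $j$, the curve $\gamma_j$ also passes through $K$. Since the times of $p_j$ converge to $t_\gamma$, the $K_j$ are later and later time-slices of the evolution of $K$. By \cite{Ham}, they become round after rescaling. This contradiction proves the corollary.
\end{proof}

\end{document}
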